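# Principal ideal domains in number fields are Euclidean, with four exceptions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Weinberger proved, assuming the generalized Riemann hypothesis (GRH), that a ring of integers with infinitely many units is Euclidean if it has class number one. We remove GRH for every number field. More generally, every principal ideal domain contained in a number field has a multiplicative integer-valued Euclidean norm, apart from four classical exceptions. In unit rank at least three we also determine the minimal Euclidean norm and the Euclidean ideal classes. The proofs use two results of 2026: Liu's zero-free half-plane for Hecke $L$-functions and OpenAI's marked Type II estimate.

## 1. Introduction

A *Euclidean norm* on a domain $R$ is an ordinal-valued function $\varphi$ on $R\setminus\{0\}$ such that, whenever $b\ne0$ and $b\nmid a$, some $q\in R$ has $\varphi(a-qb)<\varphi(b)$. Conidis, Nielsen and Tombs [CNT] constructed Euclidean domains that need arbitrarily large ordinals, and a finitely valued one with no multiplicative integer-valued norm; see also [DN].

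The oldest question of the subject is which rings of algebraic numbers are Euclidean. Its answer has been known under GRH since the 1970s. We prove it without GRH, and show that neither phenomenon of [CNT] occurs in a number field.

**Theorem 1.** *Let $R$ be a principal ideal domain contained in a number field, other than the ring of integers of $\mathbb Q(\sqrt{-d})$ for $d=19,43,67,163$. Then $R$ has a Euclidean norm $\varphi:R\setminus\{0\}\to\mathbb Z_{>0}$ with $\varphi(ab)=\varphi(a)\varphi(b)$.*

*In particular, a ring of integers with infinitely many units is Euclidean if and only if it has class number one.*

The four excluded rings have no Euclidean norm, even a transfinite one [Mo].

Let $K$ be a number field and $S$ a finite set of places containing the infinite ones. Put $s=|S|$ and $U=\mathcal O_S^\times$, so that $U$ has rank $s-1$. Call a prime $\mathfrak p\notin S$ *primitive* if $U\to(\mathcal O_K/\mathfrak p)^\times$ is onto. Theorem 1 follows from this form of Artin's primitive root conjecture.

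**Theorem 2.** *For every $K$ and $S$ with $s\ge2$, the primitive primes have positive lower density.*

**Theorem 3.** *Let $R=\mathcal O_S$ with $s\ge4$.*

*(a) If $R$ is principal, its minimal Euclidean norm is $\tau(a)=\sum_{\mathfrak p\notin S}n_{\mathfrak p}v_{\mathfrak p}(a)$, where $n_{\mathfrak p}=1$ for primitive $\mathfrak p$ and $n_{\mathfrak p}=2$ otherwise.*

*(b) Every ideal class that generates $\mathrm{Cl}(R)$ is a Euclidean ideal class in Lenstra's sense.*

### Previous results

Under GRH these theorems are due to Weinberger [W] and Lenstra [L1, L2]. Without GRH, the implication "principal implies Euclidean" was known in the following general cases.

- Certain rings $\mathcal O_S$ in Galois fields, with $S$ large (Gupta, Murty and Murty [GMM]).
- Galois fields of unit rank at least 4, and abelian fields of unit rank at least 3 (Harper and Murty [HM], following Harper [Hp]). Murty and Petersen [MP] extended this to certain fields that are Galois over a proper subfield.
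- Real quadratic fields with at most two exceptions, and cyclic cubic fields with at most one (Narkiewicz [N]). Imaginary Galois quartic fields were treated in [SSS].
- Most recently, all totally real abelian fields (Grobner [G], using [O2]). Using [Liu], Grobner also treats fields in which a suitable congruence on $p$ forces a prime of norm $p$. These include most cubic fields and some quartic and quintic families.

None of these results applies to the ring of integers of a field of degree $n\ge4$ whose normal closure has group $S_n$. Grobner's lower bound for primitive primes is of order $x/\log^2x$. Unconditional results on Euclidean ideal classes such as [GrM] assume that the Hilbert class field is abelian over $\mathbb Q$.

### Method

We follow Hooley's scheme [Ho] of excluding prime divisors $\ell$ of the index of $U$ modulo $\mathfrak p$, where $N\mathfrak p\asymp x$. The zero-free half-plane handles $\ell<x^{1/8}$, and a counting argument handles $\ell>x^{1/s}$. A Bombieri–Vinogradov theorem of level $\min(1/2,2/[K:\mathbb Q])$ always covers the range between them. That range removes a proportion at most $\log(8/s)$ of the primes. Since $8/3<e$, this suffices for $s\ge3$.

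For $s=2$ we construct primes $p$ for which $p-1$ has a very large prime factor and which satisfy a Frobenius condition that may be nonabelian over $\mathbb Q$ (Theorem 5.1). This combines the sieve of [O2, O3] with shifted convolution sums of cusp forms, in the spirit of Pitt [P].

## 2. Quoted results

Throughout, $x$ is large and $L=\log x$. The letters $\ell,p,q,Q$ denote rational primes, and $P^-(m)$ is the least prime factor of $m$. We fix a nonzero smooth function $\Psi$ supported in $(1,2)$ with $0\le\Psi\le1$.

We use class field theory and the standard tools of [IK] freely. We also use the following three results. Inputs A and B come from recent preprints; we use them as stated and do not reprove them. Inputs B and C are needed only for $s=2$.

**Input A** (Liu [Liu, Main theorem], building on [O1, O2, CT]). *No finite-order Hecke $L$-function of any number field has a zero with real part greater than $7/8$.*

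Put $W=\exp(L^{0.24})$ and $V(y)=\prod_{p\le y}(1-1/p)$. Call $m$ *rough* if it has no prime factor $\le W$. For $J\ge1$ fix $0.1<a_1<\dots<a_J<0.2$. Let $\mathcal P_i$ be the set of primes in $[\exp(L^{a_i}),\exp(2L^{a_i})]$, and call these primes *marked*. Let $\omega_i(h)$ count the primes of $\mathcal P_i$ dividing $h$, and put
$$V_i=\sum_{p\in\mathcal P_i}\frac1p=\log2+o(1),\qquad \mathcal M(h)=\prod_{i=1}^J\frac{2^{1-\omega_i(h)}\omega_i(h)}{V_i}.$$
Thus $0\le\mathcal M\ll_J1$. Call a sequence $\alpha$ on a subinterval of $[H,2H]$ *oscillating* if, for every fixed $A$,
$$\sum_m\alpha_m\chi(m)m^{it}\ll_AHL^{-A}$$
uniformly for Dirichlet characters $\chi$ of modulus at most $L^A$ and $|t|\le xL^A$.

Let $B$ be Buchstab's function, and put $D_t(v)=B(v/t)/t$. (In [O3], $D_t$ is written as the usual series of simplex integrals.)

**Input B** (OpenAI [O2, Lemma 10.2 and the proof of Proposition 10.3], as restated in [O3, §4]).

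*(i) Fix $\delta,C,D>0$. Let $H,H'\ge x^\delta$ with $HH'\asymp x$. Let $\alpha,\beta$ be bounded by $L^C$ and supported on rough integers in $[H,2H]$ and $[H',2H']$, with $\alpha$ oscillating. If $J$ is sufficiently large in terms of the fixed data, then*
$$\sum_{m,n}\alpha_m\beta_nf(mn-1)\mathcal M(mn-1)\ll xL^{-D},$$
*uniformly over all $f$ with $|f|\le1$ and $f(ph)=f(h)$ for all $h$ and all marked $p$.*

*(ii) Fix $0<t<v_-<v_+<1$. If $[H,2H]\subset[x^{v_-},x^{v_+}]$, then the sequence*
$$\mathbf 1_{P^-(m)>x^t}-\frac{D_t(\log m/L)}{LV(W)}\mathbf 1_{m\ \mathrm{rough}}$$
*is oscillating, uniformly on subintervals of $[H,2H]$.*

**Input C** (a special case of Harcos [Hc, Theorem 1]). *Let $\lambda,\lambda'$ be the normalized Fourier coefficients of fixed holomorphic or Maass cusp forms, of any level and nebentypus. Let $g(\xi,\xi')$ be smooth and supported on $\xi,\xi'\asymp X$, with $g^{(i,j)}\ll_{i,j}X^{-i-j}$. For positive integers $a,b,h$ with $(a,b)=1$,*
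$$\sum_{am-bn=h}\lambda(m)\lambda'(n)g(am,bn)\ll_\varepsilon X^{9/10+\varepsilon}.$$

## 3. Prime divisors of the index

Fix $K$ and $S$ with $s\ge2$. Put $n=[K:\mathbb Q]$ and $r=s-1$, and note that $n\le2s$. Let $w$ be the number of roots of unity in $K$.

Write $i(\mathfrak p)$ for the index of the image of $U$ in $(\mathcal O_K/\mathfrak p)^\times$, and put $K_\ell=K(\zeta_\ell,U^{1/\ell})$. For $\mathfrak p\notin S$ not dividing $\ell$,
$$\ell\mid i(\mathfrak p)\iff\mathfrak p\text{ splits completely in }K_\ell. \tag{1}$$
Let $\Pi(x)$ be the set of primes of $K$ whose norm is a rational prime in $(x,2x]$.

**Lemma 3.1.** *Fix a small $\varepsilon>0$.*

*(a) Uniformly for $z\ge2$, the number of $\mathfrak p\in\Pi(x)$ for which $i(\mathfrak p)$ has a prime factor in $(z,x^{1/8-\varepsilon}]$ is $O(x/(zL)+x^{1-\varepsilon})$.*

*(b) The number of $\mathfrak p\in\Pi(x)$ with $i(\mathfrak p)>x^{1/s+\varepsilon}$ is $O(x^{1-\varepsilon})$.*

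*Proof.* (a) Fix $u\in U\cap\mathcal O_K$ of infinite order, and put $E=K(\zeta_\ell,u^{1/\ell})$. Then $[E:K]=\ell(\ell-1)$ for all but finitely many $\ell$. The discriminants of $X^\ell-1$ and $X^\ell-u$ give $\log|d_E|\ll[E:\mathbb Q]\log\ell$.

Let $\phi\in C_c^\infty(0,\infty)$ majorize $\mathbf 1_{[1,2]}$. The function $\zeta_E$ has $O(\log|d_E|+[E:\mathbb Q]\log(|T|+2))$ nontrivial zeros with ordinate in $[T,T+1]$. The explicit formula and Input A therefore give
$$\sum_{\mathfrak a\subset\mathcal O_E}\Lambda(\mathfrak a)\phi(N\mathfrak a/x)\ll_\phi x+x^{7/8}(\log|d_E|+[E:\mathbb Q]);$$
see [G, §1] for this uniform form. Each $\mathfrak p\in\Pi(x)$ that splits completely in $E$ contributes at least $[E:K]L$. So there are $O(x/(\ell^2L)+x^{7/8})$ such primes. Now use (1) and sum over $\ell$.

(b) This is the argument of [GM]. Fix independent $u_1,\dots,u_r\in U$. Suppose that the image of $U$ modulo $\mathfrak p$ has order at most $Y$. By the pigeonhole principle, $\mathfrak p$ divides $\prod u_j^{e_j}-1$ for some nonzero vector with $|e_j|\le Y^{1/r}$. There are $O(Y)$ such elements, each with $O(Y^{1/r})$ prime divisors. This allows $O(Y^{s/r})$ primes. Take $Y=2x^{r/s-\varepsilon}$. ∎

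In low degree we remove the small primes $\ell$ by abelian conditions.

**Lemma 3.2.** *Suppose $n\le6$, and put $T=\{\ell:\ell-1\mid n\}$, so that $|T|\le3$. For odd $\ell$ let $A_\ell=K(\zeta_{\ell w})$. Let $A_2$ be a field with*
$$K(\zeta_{2w})\subset A_2\subset K\big(\sqrt{\mathcal O_K^\times}\big).$$
*If $|T|=3$, assume that $[A_\ell:K]>2$ for some $\ell\in T$. Then for each $z_0\ge7$, the compositum $\prod_{\ell\le z_0}A_\ell$ has a $K$-automorphism $\sigma$ that is nontrivial on every factor.*

*If $\mathfrak p$ has large norm and Frobenius $\sigma$, then $i(\mathfrak p)$ has no prime factor $\le z_0$.*

*Proof.* Each $A_\ell/K$ is a nontrivial abelian subextension of $K_\ell/K$, unramified at the finite primes not above $\ell$. A group is never a union of two proper subgroups. By Scorza's classical theorem, it is a union of three only if all three have index 2. So some $\sigma$ is nontrivial on $A_\ell$ for all $\ell\in T$.

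Let $\ell\notin T$. Then $A_\ell=K(\zeta_\ell)$ is ramified over $K$ at some prime above $\ell$. Otherwise $\ell-1$ would divide every ramification index of $\ell$ in $K$, and hence would divide $n$. If $\sigma$ is trivial on $A_\ell$, multiply it by a suitable inertia element at that prime. This does not change $\sigma$ on the other factors. The last assertion follows from (1). ∎

## 4. Unit rank at least two

Fix a finite abelian extension $F/K$ and $\sigma\in\mathrm{Gal}(F/K)$. Put $\varrho(\mathfrak p)=\Psi(N\mathfrak p/x)\log N\mathfrak p$ if $\mathfrak p\in\Pi(x)$ has Frobenius $\sigma$, and $\varrho(\mathfrak p)=0$ otherwise. The total mass is $X=\sum\varrho(\mathfrak p)\asymp x$.

The next estimate has the same level as the automorphic Bombieri–Vinogradov theorem of [JLTW]. We prove it directly, since Hecke characters of $K$ are not known in general to induce automorphic representations over $\mathbb Q$.

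**Proposition 4.1.** *Let $\vartheta=\min(1/2,2/n)$ and $\varepsilon>0$. Then*
$$\sum_{x^\varepsilon<\ell\le x^{\vartheta-\varepsilon}}\Big|\sum_{N\mathfrak p\equiv1\ (\ell)}\varrho(\mathfrak p)-\frac X{\ell-1}\Big|=o(x).$$

*Proof.* Including prime powers and primes of higher degree costs $x^{1/2+o(1)}$, because each $N\mathfrak a-1$ has $O_\varepsilon(1)$ prime factors above $x^\varepsilon$. By orthogonality, it suffices to save a power of $x$ in
$$\frac1Y\sum_{Y<\ell\le2Y}\ \sum_{\chi\ne1\bmod\ell}\Big|\sum_{\mathfrak a}\Lambda(\mathfrak a)\eta(\mathfrak a)\chi(N\mathfrak a)\Psi(N\mathfrak a/x)\Big|. \tag{2}$$
Here $\eta$ is a fixed primitive Hecke character of finite order, and $x^\varepsilon\le Y\le x^{\vartheta-\varepsilon}$. Apply Vaughan's identity for ideals, with both cutoffs equal to $y=x^{\varepsilon/10}$.

In the Type II sums, group ideals by norm and separate the variables by Mellin inversion. The coefficients are $x^{o(1)}$ and independent of $\chi$. The lengths satisfy $H,H'\gg y$ and $HH'\asymp x$. By Cauchy's inequality and the large sieve for Dirichlet characters, the contribution to (2) is
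$$\ll x^{1/2+o(1)}Y^{-1}(H+Y^2)^{1/2}(H'+Y^2)^{1/2}\ll x^{o(1)}\Big(\frac xY+\frac x{\sqrt y}+Yx^{1/2}\Big).$$
This saves a power of $x$.

For the Type I sums, note that for large $\ell$ the character $\psi=\eta\cdot(\chi\circ N)$ is primitive and nonprincipal. Its $L$-function has conductor $\asymp Y^n$ and one of finitely many gamma factors. Its coefficients are $\chi(m)\sum_{N\mathfrak a=m}\eta(\mathfrak a)$.

The approximate functional equation [IK, Theorem 5.3] represents $L(\frac12+it,\psi)$ by sums of length $(Y(1+|t|))^{n/2+o(1)}$. Separate $\ell$ from the cutoff using its Mellin integral, and apply the large sieve. This gives
$$\sum_\ell\sum_{\chi\ne1}|L(\tfrac12+it,\psi)|^2\ll(Y^2+Y^{n/2})Y^{o(1)}(1+|t|)^{O(1)}\ll Y^{1/\vartheta+o(1)}(1+|t|)^{O(1)}.$$
The outer variable $\mathfrak d$ of a Type I sum has norm at most $y^2$. By Mellin inversion, the inner sum is
$$\ll_AL\,(x/N\mathfrak d)^{1/2}\int_{\mathbb R}|L(\tfrac12+it,\psi)|(1+|t|)^{-A}\,dt.$$
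Cauchy's inequality over the $O(Y^2)$ characters bounds the contribution to (2) by
$$x^{1/2+o(1)}\,y\,Y^{1/(2\vartheta)}\le x^{1-9\varepsilon/10+o(1)}.\qquad∎$$

Let $\delta_\ell$ be the relative density, among the primes with Frobenius $\sigma$, of those that split completely in $K_\ell$. By Chebotarev's theorem it is $0$ or $1/[FK_\ell:F]$. We claim that
$$\zeta_\ell\notin K\quad\Longrightarrow\quad K_\ell/K\text{ is nonabelian and }\delta_\ell\le\ell^{-r}. \tag{3}$$
Indeed, $K'=K(\zeta_\ell)$ has degree prime to $\ell$ over $K$, so $U/U^\ell$ injects into $K'^\times/K'^{\times\ell}$. Thus $\mathrm{Gal}(K_\ell/K')$ has order $\ell^r$. The group $\mathrm{Gal}(K'/K)$ acts on it through the nontrivial cyclotomic character, so it is the commutator subgroup of $\mathrm{Gal}(K_\ell/K)$. Hence $F\cap K_\ell\subset K'$, which proves (3).

**Proposition 4.2.** *If $s\ge3$ and*
$$\sum_\ell\delta_\ell+\max\{0,\log(8/s)\}<1,$$
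*then the primitive primes with Frobenius $\sigma$ have positive lower density.*

*Proof.* We bound the proportion of the mass $X$ carried by primes whose index has a prime factor $\ell$ in each of five ranges. Each bound holds up to $o(1)$.

| Range of $\ell$ | Upper bound | Reason |
|---|---|---|
| $\ell\le z$ | $\sum\delta_\ell$ | (1) and Chebotarev |
| $z<\ell\le x^{1/8-\varepsilon}$ | $O(1/z)$ | Lemma 3.1(a) |
| $x^{1/8-\varepsilon}<\ell\le x^{1/s-\varepsilon}$ | $\max\{0,\log(8/s)\}+O(\varepsilon)$ | Proposition 4.1 and Mertens |
| $x^{1/s-\varepsilon}<\ell\le x^{1/s+\varepsilon}$ | $O(\varepsilon)$ | Brun–Titchmarsh |
| $\ell>x^{1/s+\varepsilon}$ | $0$ | Lemma 3.1(b) |

The third and fourth rows use only that $\ell\mid N\mathfrak p-1$. Proposition 4.1 applies because $n\le2s$ gives $\vartheta\ge1/s$. The implied constants depend only on $K,S,F,\Psi$. For large $z$ and small $\varepsilon$, the bounds add up to less than 1. ∎

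**Corollary 4.3.** *Let $s\ge4$. Suppose there is no $\ell$ with $K_\ell\subset F$ and $\sigma|_{K_\ell}=1$. Then the primitive primes with Frobenius $\sigma$ have positive lower density.*

*Proof.* For $\ell\mid w$, the extension $K_\ell/K$ is abelian with group $(\mathbb Z/\ell)^s$. Put $F'=F\prod_{\ell\mid w}K_\ell$. For each $\ell\mid w$, the hypothesis provides a lift of $\sigma$ to $F'$ that is nontrivial on $K_\ell$. This condition involves only the $\ell$-primary component of the lift, so a single lift satisfies all of them.

For that lift, $\delta_\ell=0$ when $\ell\mid w$. By (3), $\sum\delta_\ell\le\sum_{\ell\ge3}\ell^{-3}<1/8$. Since $1/8+\log2<1$, Proposition 4.2 applies. ∎

**Proof of Theorem 2 for $s\ge3$.** For $s\ge4$, take $F=K$ in Corollary 4.3.

For $s=3$ we have $n\le6$. Apply Lemma 3.2 with $z_0=100$ and $A_2=K(\sqrt{\mathcal O_K^\times})$. If $|T|=3$, then $n\ge4$ and $[A_2:K]\ge4$, as the lemma requires. For the resulting $F$ and $\sigma$ we have $\delta_\ell=0$ for $\ell\le100$. So $\sum\delta_\ell<0.01$ by (3). Since $\log(8/3)<0.981$, Proposition 4.2 applies. ∎

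## 5. Shifted primes with a Frobenius condition

In this section $n$ is an integer variable.

**Theorem 5.1.** *Let $k$ be a quadratic field, $E/k$ a finite abelian extension, and $\sigma\in\mathrm{Gal}(E/k)$. Let $z_0\ge2$ be at least as large as every prime ramified in $E/\mathbb Q$. There is $c>0$ such that, for every $z\ge z_0$ and all $x\ge x_0(z)$, at least $cx/(L\log z)$ primes $p\in(x,2x)$ satisfy:*

1. *$p=N\mathfrak q$ for a prime $\mathfrak q$ of $k$ with Frobenius $\sigma$;*
2. *$p-1$ has a prime factor greater than $x^{0.9}$;*
3. *$p-1$ has no prime factor in $(z_0,z]$.*

### 5.1. The weights

For a character $\eta$ of $\mathrm{Gal}(E/k)$, viewed as a primitive Hecke character, put $\lambda_\eta(n)=\sum_{N\mathfrak a=n}\eta(\mathfrak a)$. Let $E_0=E\cap\mathbb Q^{\mathrm{ab}}$. The characters that factor through $\mathrm{Gal}(E_0/k)$ are exactly those of the form $\chi\circ N$. Call the others *cuspidal*. By Hecke and Maass, for cuspidal $\eta$ the $\lambda_\eta(n)$ are the normalized coefficients of a holomorphic or Maass cusp form.

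Choose an even $M$, composed of primes $\le z_0$, with $E_0\subset\mathbb Q(\zeta_M)$. Choose a reduced class $u\bmod M$ inducing $\sigma|_{E_0}$. Let $\nu(p)\le2$ count the primes $\mathfrak q$ in condition 1. For large $p\equiv u\pmod M$, orthogonality gives
$$\nu(p)=\frac2{[E:E_0]}+\frac1{[E:k]}\sum_{\eta\text{ cuspidal}}\bar\eta(\sigma)\lambda_\eta(p). \tag{4}$$

We will choose small constants $\kappa,b\in(0,1/100)$, and then $J$. None of these depends on $z$. Terms $o(1)$ may depend on all the parameters.

Let $\mathcal B$ be the set of positive integers that have no prime factor in $(z_0,z]$ and have exactly one prime factor above $x^{\kappa/4}$, counted with multiplicity. Let $f$ be the indicator function of the integers
$$mQ\qquad(m\in\mathcal B,\quad Q>x^{1-\kappa}\text{ prime},\quad Q\equiv1\bmod M).$$
For large $x$, we have $f(ph)=f(h)$ for all marked $p$. Define
$$a(n)=\mathbf 1_{n\equiv u\ (M)}\Psi(n/x)f(n-1)\mathcal M(n-1).$$
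We shall prove
$$\sum_pa(p)\gg\frac x{L\log z}, \tag{5}$$
with a constant independent of $z$, and
$$\sum_p\lambda_\eta(p)a(p)\log p=o(x)\qquad(\eta\text{ cuspidal}). \tag{6}$$
By (4), these give $\sum_p\nu(p)a(p)\gg x/(L\log z)$. Since $\nu a\ll_J1$, the theorem follows.

For $\alpha,\beta$ as in Input B(i), we have
$$\sum_{m,n}\alpha_m\beta_na(mn)\ll xL^{-10} \tag{7}$$
once $J$ is large. To see this, expand the congruence in characters modulo $M$. Expand $\Psi$ in a Mellin integral truncated at height $L$, with negligible error. The resulting twists of $\alpha$ are still oscillating. The parameter $z$ enters only through $f$, so it does not affect the choice of $J$.

### 5.2. Proof of (5)

This part adapts the sieve of [O2, O3].

If $a(n)\ne0$, then $n=mQ+1$ uniquely, with $m\in\mathcal B$, $m<2x^\kappa$ and $m\equiv u-1\pmod M$. Moreover $\mathcal M(n-1)=\mathcal M(m)$. Sums over $m$ in this subsection run over these integers. Put
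$$X_m=\frac1{\varphi(M)}\int_{x^{1-\kappa}}^\infty\Psi\Big(\frac{mt+1}x\Big)\frac{dt}{\log t},$$
where $\varphi$ is Euler's function. For $m\le x^\kappa/2$ we have $X_m\asymp_Mx/(mL)$.

Let $g_m(d)=\mathbf 1_{(d,mM)=1}/\varphi(d)$. The Bombieri–Vinogradov theorem gives, uniformly in $m$,
$$\sum_{d\le x^{1/2-2\kappa/3}}\Bigg|\sum_{\substack{Q>x^{1-\kappa},\ Q\equiv1\ (M)\\ d\mid mQ+1}}\Psi\Big(\frac{mQ+1}x\Big)-g_m(d)X_m\Bigg|\ll_A\frac x{mL^A}. \tag{8}$$
Uniformly for $y\ge W$, we have $\prod_{p\le y}(1-g_m(p))=(1+o(1))\mathfrak S_mV(y)$, where
$$\mathfrak S_m=\prod_{p\mid mM}\Big(1-\frac1p\Big)^{-1}\prod_{p\nmid mM}\Big(1-\frac1{(p-1)^2}\Big)\asymp_M\frac m{\varphi(m)}.$$

Put $Z=\sum_m\mathcal M(m)\mathfrak S_mX_m$. We first show that
$$Z\gg_{M,\kappa,J}x/\log z. \tag{9}$$
Let $m_0=\gcd(u-1,M)$, so that $u-1$ is $m_0$ times a unit modulo $M$. Keep only the integers $m=m_0p_1\cdots p_Jm_1q$ in which:

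- $p_i\in\mathcal P_i$ for each $i$;
- $m_1\le x^{\kappa/4}$ has no marked prime factor and no prime factor $\le z$;
- $q\in(x^{\kappa/4},x^{\kappa/2}]$ lies in a reduced class modulo $M$ that makes $m\equiv u-1$.

The sum of $\mathcal M(m)/(p_1\cdots p_J)$ over the $p_i$ is 1, and $\sum1/q\gg_M1$ in each reduced class. Also
$$\sum\frac1{m_1}\ge V(z)\prod_{p\text{ marked}}\Big(1-\frac1p\Big)\sum_{j\le x^{\kappa/4}}\frac1j\gg_{\kappa,J}\frac L{\log z}.$$
This proves (9).

Sorting composite numbers by their least prime factor gives $\sum_pa(p)=S_0-S_1-S_2$, where
$$S_0=\sum_{P^-(n)>x^b}a(n),\qquad S_1=\sum_{x^b<p\le x^{1/2-\kappa}}\ \sum_{P^-(n)\ge p}a(pn),$$
and $S_2$ is the corresponding sum over $x^{1/2-\kappa}<p\le\sqrt{2x}$.

*The sum $S_0$.* Apply the fundamental lemma of the sieve for each $m$, with level $x^{1/3}$, and use (8). With $\gamma$ denoting Euler's constant,
$$S_0=\frac ZL\Big(\frac{e^{-\gamma}}b+O\big(b^{-1}e^{-1/(3b)}\big)+o(1)\Big).$$
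The implied constant is absolute.

*The sum $S_1$.* Take a fixed fine partition $(t_j)$ of $[b,1/2-\kappa]$. For $x^{t_j}<p\le x^{t_{j+1}}$, weaken the condition on $n$ to $P^-(n)>x^{t_j}$. Apply (7) on dyadic ranges, using Input B(ii) with $v_-=1/2$ and $v_+=1-b/2$. With negligible error, this replaces the condition on $n$ by the weight
$$\frac{D_{t_j}(\log n/L)}{LV(W)}\mathbf 1_{n\text{ rough}}.$$
Now apply the fundamental lemma for each $m$ and $p$, sifting by the primes up to $W$ with level $x^{\kappa/3}$. The moduli $pd$ that occur are distinct and lie in the range of (8). Hence
$$\sum_{x^{t_j}<p\le x^{t_{j+1}}}\ \sum_{n\text{ rough}}a(pn)\le ZV(W)\Big(\log\frac{t_{j+1}}{t_j}+o(1)\Big).$$
Since $D_t(v)$ is continuous and nonnegative, a sufficiently fine partition gives
$$S_1\le\frac ZL\Big(\int_b^{1/2}D_t(1-t)\frac{dt}t+b+o(1)\Big).$$
Recall that $(vB(v))'=B(v-1)$, $2B(2)=1$ and $B(v)=e^{-\gamma}+O(v^{-2})$. The integral therefore equals
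$$\int_2^{1/b}B(v-1)\,dv=\frac{B(1/b)}b-1=\frac{e^{-\gamma}}b-1+O(b).$$

*The sum $S_2$.* Here $n$ must be prime. For fixed $m$ and $p$, the solutions of $pn-mQ=1$ are $n=n_0+mt$ and $Q=Q_0+pt$. The integer $t$ lies in an interval of length $x/(pm)>x^{1/3}$, and the two linear forms have determinant $\pm1$. By the upper bound sieve, both are prime for $O(x/(p\varphi(m)L^2))$ values of $t$. Since $\sum1/p\ll\kappa$,
$$S_2\ll\frac{\kappa x}{L^2}\sum_m\frac{\mathcal M(m)}{\varphi(m)}\le C_M\frac{\kappa Z}L+O_J\Big(\frac x{L^2}\Big).$$
The last term accounts for $x^\kappa/2<m<2x^\kappa$. The constant $C_M$ depends only on $M$ and $\Psi$.

Altogether,
$$\sum_pa(p)\ge\big(1-O(b)-O_M(\kappa)-o(1)\big)\frac ZL.$$
Choose $b$ and $\kappa$ small. Then (9) gives (5).

### 5.3. Proof of (6)

Write $\lambda=\lambda_\eta$. Let $\lambda^*$ be its Dirichlet inverse, and put $\Lambda_\eta=\lambda^**(\lambda\log)$. With $\tau_j$ denoting the divisor functions, we have $|\lambda|,|\lambda^*|\le\tau_2$ and $|\Lambda_\eta|\le2\Lambda$. Prime powers are negligible, so it suffices to bound $\sum_{n\text{ rough}}\Lambda_\eta(n)a(n)$.

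Put $y=x^{\kappa/100}$. On integers greater than $y$, Vaughan's identity reads
$$\Lambda_\eta=\lambda^*_{\le y}*(\lambda\log)-\lambda^*_{\le y}*(\Lambda_\eta)_{\le y}*\lambda+(\Lambda_\eta)_{>y}*(\lambda^*_{>y}*\lambda). \tag{10}$$
It remains true when every function is restricted to rough integers.

*Type II.* Let $\alpha=(\Lambda_\eta)_{>y}$ and $\beta=\lambda^*_{>y}*\lambda$, both restricted to rough integers. Since $|\beta|\le\tau_4$, the terms with $|\beta_n|>L^{20}$ contribute
$$\ll_JxL^{-19}\sum_{n\le2x}\tau_4(n)^2/n\ll xL^{-3}.$$

For every Dirichlet character $\chi$, the character $\eta\cdot(\chi\circ N)$ is nonprincipal, because $\eta$ is cuspidal. Suppose $\chi$ has modulus at most $L^A$. By Input A, the logarithmic derivative of the corresponding $L$-function is $L^{O(1)}$ at real part at least $9/10$ and height at most $x^3$. Perron's formula then saves a power of $x$ in $\sum\Lambda_\eta(m)\chi(m)m^{it}$, on subintervals of dyadic ranges between $y$ and $2x$, for $|t|\le x^2$. Non-rough prime powers contribute only $x^{o(1)}$.

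So $\alpha$ is oscillating on each dyadic range. By (7), the last term of (10) contributes $o(x)$.

*Type I.* The other two terms have an outer variable $d\le y^2$ with coefficients $O(L\tau_3(d))$. Writing $\log n=\log(x/d)+\log(dn/x)$ absorbs the logarithm, provided we also allow $\Psi(t)\log t$ in place of $\Psi(t)$.

To remove the roughness condition, use
$$\lambda\mathbf 1_{\text{rough}}=\lambda*(\lambda^*\mathbf 1_{W\text{-smooth}}).$$
Rankin's trick gives
$$\sum_{e>y,\ e\ W\text{-smooth}}\tau_2(e)/e\ll L^{O(1)}y^{-1/\log W}\ll_AL^{-A}.$$
So the smooth variable may be restricted to $e\le y$. It now suffices to prove, uniformly for $d\le y^3$, that
$$\sum_n\lambda(n)a(dn)\ll x^{1-\kappa/9}. \tag{11}$$

In this sum $dn-1=qh$ uniquely, where $q\in(x^{\kappa/4},2x^\kappa)$ is prime and $h$ is $Q$ times an $x^{\kappa/4}$-smooth integer. The remaining conditions in $f$ concern only $h$, and $\mathcal M(qh)=\mathcal M(h)$. Restrict $q$ to a dyadic range $(Y,2Y]$ and to one class modulo $M$. The congruence $qh+1\equiv u$ then also concerns only $h$.

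Put $\lambda=0$ on non-integers. By Cauchy's inequality in $h$, the square of the absolute value of this part of (11) is
$$\ll_J\frac xY\sum_{q_1,q_2}\Bigg|\sum_h\lambda\Big(\frac{q_1h+1}d\Big)\bar\lambda\Big(\frac{q_2h+1}d\Big)\Psi\Big(\frac{q_1h+1}x\Big)\Psi\Big(\frac{q_2h+1}x\Big)\Bigg|,$$
where $h$ now runs over all positive integers. The terms with $q_1=q_2$ contribute $O(x^{2+\varepsilon}/Y)$.

For $q_1<q_2$, put $n_i=(q_ih+1)/d$. Then
$$q_2n_1-q_1n_2=(q_2-q_1)/d.$$
Conversely, an integer solution satisfies $q_2(dn_1-1)=q_1(dn_2-1)$, so it comes from a unique $h$. Thus the inner sum is either empty or a sum as in Input C, with $X=xY/d$. It is $O((xY)^{9/10+\varepsilon})$. The case $q_1>q_2$ is symmetric.

Since $x^{\kappa/4}\le Y\le2x^\kappa$ and $\kappa<1/100$, the whole expression is
$$\ll x^{2+\varepsilon}/Y+(xY)^{19/10+\varepsilon}\ll x^{2-\kappa/4+\varepsilon}.$$
Taking square roots and summing over the $O_M(L)$ parts proves (11). This proves (6), and hence Theorem 5.1. ∎

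## 6. Unit rank one

**Proof of Theorem 2 for $s=2$.** The field $K$ is $\mathbb Q$, quadratic, complex cubic, or totally complex quartic. Put $z_0=\max(7,|d_K|)$. We first choose $k,E,\sigma$ as in Theorem 5.1 with the following property.

$(*)$ *Every large $p$ satisfying condition 1 of that theorem is the norm of a prime $\mathfrak p$ of $K$ whose index has no prime factor $\le z_0$.*

Let $M_0=4\prod_{\ell\le z_0}\ell$. In Cases 1 and 2 we arrange that $p\equiv3\pmod4$ and $p\not\equiv1\pmod\ell$ for odd $\ell\le z_0$. This controls the index, because $-1\in U$ is then a non-square.

*Case 1: $K$ is $\mathbb Q$ or complex cubic.* Take $k=\mathbb Q(\sqrt5)$ and $E=\mathbb Q(\zeta_{M_0})$, and let $\sigma$ be complex conjugation. Then $p\equiv-1\pmod{M_0}$. In the cubic case $d_K<0$, so $(d_K/p)=-1$. The Frobenius in $S_3$ is then a transposition, and $K$ has a prime of norm $p$.

*Case 2: $K$ is quartic with no quadratic subfield.* Its normal closure $\widetilde K$ has group $S_4$ or $A_4$, and $d_K>0$. Take $k=\mathbb Q(\sqrt{d_K})$ in the first case and $k=\mathbb Q(\sqrt5)$ in the second. Then $k$ is real and $\mathrm{Gal}(\widetilde Kk/k)=A_4$. Let $k_3/k$ be the cyclic cubic subextension, and put $E=k_3(\zeta_{M_0})$.

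Let $\sigma$ be complex conjugation times an element of 3-power order that is nontrivial on $k_3$. The Frobenius in $A_4$ is then a 3-cycle. It fixes one embedding of $K$, so $K$ has a prime of norm $p$. Modulo 4 and modulo each odd $\ell\le z_0$, the class of $p$ is $-1$ times an element of odd order, so it is not 1.

*Case 3: $K$ contains a quadratic field $k$.* Apply Lemma 3.2. If $K=k$, then $|T|=2$. If $K$ is quartic and $\sqrt5\notin K$, then $[A_5:K]=4$. In both situations take $A_2=K(\zeta_{2w})$.

If $K$ is quartic and contains $\sqrt5$, take $k=\mathbb Q(\sqrt5)$ and $A_2=K(\zeta_{2w},\sqrt\epsilon)$, where $\epsilon=(1+\sqrt5)/2$. Then $[A_2:K]=4$. Otherwise $\epsilon\zeta=\beta^2$ for some $\beta\in K$ and root of unity $\zeta\in K$. This would give $N_{K/k}\beta=\pm\epsilon$, which is impossible because norms from $K$ to $k$ are totally positive.

In each situation $E=\prod_{\ell\le z_0}A_\ell$ is abelian over $k$, and the element $\sigma$ of Lemma 3.2 fixes $K$. A prime $\mathfrak q$ with Frobenius $\sigma$ therefore splits completely in $K$, and the primes above it have Frobenius $\sigma$. This gives $(*)$.

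In all three cases, only primes $\le z_0$ ramify in $E$. By Theorem 5.1, there are at least $cx/(L\log z)$ primes $\mathfrak p\in\Pi(x)$ for which every prime factor of $i(\mathfrak p)$ lies in $(z,2x^{0.1})$ or exceeds $x^{0.9}$. By Lemma 3.1 with $\varepsilon=1/100$, only $O(x/(zL)+x^{0.99})$ of them fail to be primitive. Fix $z$ large. ∎

**Remark.** The same argument gives positive lower density in Artin's original conjecture, for which [O2] gives $\gg x/L^2$ primes. Let $g$ be an integer that is neither $-1$ nor a square. Take $z_0=\max(7,|g|)$ and $E=\mathbb Q(\zeta_{M_0})$.

There is a class modulo $M_0$ on which $(g/\cdot)=-1$ and which is not 1 modulo any odd $\ell\le z_0$. If the character has conductor 3, take the class $-1$. Otherwise adjust the component at 2 or at a prime $\ell\ge5$ dividing the conductor. This class fixes a quadratic field $k\subset\mathbb Q(\zeta_8)$. Now apply Theorem 5.1 and the proof of Lemma 3.1, with $\langle g\rangle$ in place of $U$.

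## 7. The Euclidean algorithms

Let $R=\mathcal O_S$. For a nonzero ideal $\mathfrak b$, put $G_{\mathfrak b}=(R/\mathfrak b)^\times/\mathrm{im}\,U$. The ray class group of $R$ modulo $\mathfrak b$ lies in an exact sequence
$$1\to G_{\mathfrak b}\to\mathrm{Cl}_{\mathfrak b}(R)\to\mathrm{Cl}(R)\to1.$$
It is the Galois group of an abelian extension $F_{\mathfrak b}/K$ that is unramified outside $\mathfrak b$ and split at $S$. Primes are equidistributed among its classes.

Suppose $R$ is principal. If $a$ and $b$ are coprime, every prime ideal in the class of $a$ in $G_{(b)}$ has a generator congruent to $a$ modulo $b$. Call $\theta$ *additive* if $\theta(ab)=\theta(a)+\theta(b)$. To check that an additive function is Euclidean, we may divide by the greatest common divisor. So we may assume that $a,b$ are coprime and $b$ is not a unit.

### Proof of Theorem 1

First let $R=\mathcal O_S$ with $2\le s<\infty$. We use a variant of Harper's argument [Hp]. Call a prime $\mathfrak q$ *good* if every class of $G_{\mathfrak q}$ contains a primitive prime. By Theorem 2, the primitive primes have lower density $\delta>0$.

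Let $\mathfrak q_1,\dots,\mathfrak q_t$ be distinct primes that are not good. The group $G_{\mathfrak q_1\cdots\mathfrak q_t}$ surjects onto $\prod G_{\mathfrak q_j}$, and the primitive primes miss a class in each factor. Equidistribution gives
$$\delta\le\prod_j\Big(1-\frac1{|G_{\mathfrak q_j}|}\Big)\le\prod_j\Big(1-\frac1{N\mathfrak q_j}\Big).$$
Hence $\sum1/N\mathfrak q$ converges over the primes that are not good. It diverges over the primes in any ray class. So every ray class contains a good prime.

Define an additive function $\theta$, zero on units, by giving weight 2 to primitive primes, weight 3 to the other good primes, and weight 4 to the rest. Let $a,b$ be coprime, with $b$ not a unit.

- If $\theta(b)=2$, then $b$ is a primitive prime, and $a$ is congruent to a unit.
- If $\theta(b)=3$, then $b$ is a good prime, and $a$ is congruent to a prime element of weight 2.
- If $\theta(b)\ge4$, then $a$ is congruent to a good prime element, of weight at most 3.

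So $\theta$ is Euclidean, and $2^\theta$ is a multiplicative Euclidean norm.

Now let $R$ be any principal ideal domain whose fraction field $K$ is a number field. It is integrally closed, so it contains $\mathcal O_K$ and equals $\mathcal O_S$ for a possibly infinite set $S$.

If $S$ is infinite, choose a finite $S_0\subset S$ with $|S_0|\ge2$ that contains the infinite places and generates $\mathrm{Cl}(\mathcal O_K)$. Take $\theta$ for $\mathcal O_{S_0}$, and define $\theta'$ on $R$ by changing the weights of the primes in $S$ to zero. After multiplying by units of $R$, we may assume that $a,b\in\mathcal O_{S_0}$ and that $b$ has no prime factor in $S\setminus S_0$. A remainder $\rho$ for $\theta$ then satisfies $\theta'(\rho)\le\theta(\rho)<\theta(b)=\theta'(b)$. So $2^{\theta'}$ is the required norm.

If $|S|=1$, then $R$ is $\mathbb Z$ or, by the Heegner–Baker–Stark theorem, one of nine imaginary quadratic rings. Apart from the four listed, these are Euclidean for the absolute norm. ∎

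### Proof of Theorem 3

The deductions follow Lenstra [L1, L2], with Corollary 4.3 in place of GRH. We use two facts.

- If $K_\ell\subset F_{\mathfrak b}$, then by (3) we have $\ell\mid w$ and $\mathrm{Gal}(K_\ell/K)\cong(\mathbb Z/\ell)^s$.
- The group $G_{\mathfrak b}$ is cyclic if $\mathfrak b$ is prime or a product of two distinct primitive primes. If $\mathfrak b=\mathfrak q^2$ with $\mathfrak q$ primitive, it is a quotient of $(1+\mathfrak q)/(1+\mathfrak q^2)$.

**(a)** Put $\theta=\sum n_{\mathfrak p}v_{\mathfrak p}$. Let $a,b$ be coprime and $\mathfrak b=(b)$. If $\theta(b)=1$, a unit is a remainder. If $\theta(b)\ge3$, any prime element congruent to $a$ is a remainder.

Let $\theta(b)=2$. If the class of $a$ in $G_{\mathfrak b}$ is trivial, a unit is a remainder. Otherwise Corollary 4.3 supplies a primitive prime in that class, once we know that $K_\ell\subset F_{\mathfrak b}$ forces $K_\ell=F_{\mathfrak b}$.

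So suppose $K_\ell\subset F_{\mathfrak b}$. By the two facts, $\mathfrak b=\mathfrak q^2$ with $\mathfrak q\mid\ell$. Let $e$ and $f$ be the ramification index and residue degree of $\mathfrak q$. If $e\ge2$, then $|G_{\mathfrak b}|\le\ell^f\le\ell^{n/2}\le\ell^s$.

If $e=1$, then $\ell=2$, since $\zeta_\ell\in K$. Suppose a unit $u$ is a square modulo $\mathfrak q^2$. Then $K(\sqrt u)\subset F_{\mathfrak b}$ is unramified at $\mathfrak q$. It is therefore unramified everywhere and split at $S$, so it equals $K$ because $R$ is principal. Thus $U/U^2$, of order $2^s$, embeds in $(R/\mathfrak q^2)^\times$ modulo squares, which has order $2^f$. Hence $|G_{\mathfrak b}|=2^{f-s}\le2^s$.

In both cases $K_\ell=F_{\mathfrak b}$. So $\theta$ is Euclidean, and the minimal norm satisfies $\tau\le\theta$.

Conversely, a prime element $\pi$ has $\tau(\pi)\ge1$, with equality only if it is primitive. Lenstra's inequality $\tau(ab)\ge\tau(a)+\tau(b)$, recalled in [CNT, §3], now gives $\tau\ge\theta$.

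**(b)** A fractional ideal $C$ is *Euclidean* if there is a function $\theta$ from the nonzero ideals of $R$ to a well-ordered set with the following property. For every $\mathfrak b$ and every $\xi\in\mathfrak b^{-1}C\setminus C$, some $\xi'\equiv\xi\pmod C$ satisfies $\theta(\xi'\mathfrak bC^{-1})<\theta(\mathfrak b)$.

Suppose $[C]$ generates $\mathrm{Cl}(R)$. Give weight 1 to the primitive primes in $[C]$ that do not divide $w$. Give every other prime $\mathfrak p$ the least weight $j\ge2$ with $[\mathfrak p]=[C]^j$. Extend additively to ideals, so that $[\mathfrak b]=[C]^{\theta(\mathfrak b)}$.

Put $\mathfrak a=\xi\mathfrak bC^{-1}$. By additivity we may assume that $\mathfrak a$ and $\mathfrak b$ are coprime and $\mathfrak b\ne R$. Every integral ideal in the ray class of $\mathfrak a$ modulo $\mathfrak b$ equals $\xi'\mathfrak bC^{-1}$ for some $\xi'\equiv\xi\pmod C$. This ray class lies over $[C]^{\theta(\mathfrak b)-1}$.

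- If $\theta(\mathfrak b)=1$, then $G_{\mathfrak b}=1$ and the ray class contains $R$, of weight 0.
- If $\theta(\mathfrak b)\ge3$, every prime in the ray class has weight at most $\theta(\mathfrak b)-1$.
- If $\theta(\mathfrak b)=2$, the $\ell$-part of $G_{\mathfrak b}$ is cyclic for each $\ell\mid w$. So $\mathrm{Cl}_{\mathfrak b}(R)$ has $\ell$-rank at most $2<s$, and no $K_\ell$ lies in $F_{\mathfrak b}$. By Corollary 4.3, the ray class contains a prime of weight 1.

Hence $C$ is Euclidean. ∎
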